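\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb,booktabs}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\prob}{\ensuremath{1|\mathrm{prec}|\sum w_jC_j}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step #1}\ }

\begin{document}
\title{Minimizing weighted completion time under precedence constraints in
subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Weighted completion time in subexponential time}
\institute{}
\maketitle

\begin{abstract}
In the problem \prob, $n$ partially ordered jobs are to be sequenced on one
machine so that the weighted sum of their completion times is minimum. Dynamic
programming solves it in time $O^*(2^n)$. For every $\varepsilon>0$ we give a
deterministic exact algorithm with running time
$2^{\varepsilon n}U^{O_\varepsilon(1)}$, where $U$ bounds the number of jobs,
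the total processing time and the total weight. The problem is thus solvable in
time $2^{o(n)}$, for arbitrary partial orders, whenever the numbers have $o(n)$
bits. This includes the strongly NP-hard case of polynomially bounded numbers.
The condition on the numbers cannot be dropped unless \textsc{Subset Sum} is
solvable in time $2^{o(n)}$. The algorithm combines Sidney's decomposition with
a version of subexponential tensor network contraction for nodes of very
different sizes.
\end{abstract}

\section{Introduction}

An instance of \prob{} is a set $V$ of $n$ \emph{jobs} with a strict partial
order $\prec$, where each job $v$ has a \emph{processing time} $p_v$ and a
\emph{weight} $w_v$, both non-negative integers. A \emph{schedule} is a linear
extension of $\prec$. The \emph{completion time} $C_v$ is the total processing
time of $v$ and all jobs before it. We seek a schedule of minimum \emph{cost}
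$\sum_v w_vC_v$. This is one of the basic problems of scheduling theory. Without
precedence constraints it is solved by sorting~\cite{Smith}. With them it is
strongly NP-hard, even for unit weights~\cite{Lawler,LRK}.

{\bf Prior to our work.}
Dynamic programming over subsets in the style of Held and Karp~\cite{HK} takes
time $O^*(2^n)$, where $O^*$ hides factors polynomial in the input length.
Woeginger~\cite{Woeginger} asked whether the base $2$ can be lowered. Cygan,
Pilipczuk, Pilipczuk and Wojtaszczyk~\cite{CPPW} lowered it to $2-\delta$, for a
very small constant $\delta>0$, in the case of unit weights. To our knowledge,
no subexponential algorithm has been published, even for unit weights and
polynomially bounded processing times.

In October 2026, two preprints gave $2^{o(n)}$ time algorithms for
3-SAT~\cite{Claude,OpenAI}. Gaspers~\cite{Gaspers}, following~\cite{Claude},
showed that the partition function of a system of constraints with total width
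$L$ and maximum width $B$ can be computed with $2^{O(L/\sqrt{\log(2+L/B)})}$
ring operations. These results do not apply to \prob{} directly. A schedule has
$\Theta(n\log n)$ bits, the partial order may have $\Theta(n^2)$ cover
relations, and the cost has a term for every pair of jobs.

{\bf Our techniques and results.}
Let $U=\max\{n,\sum_vp_v,\sum_vw_v\}$. Our main result, Theorem~\ref{thm:main},
is that \prob{} can be solved deterministically in time
$2^{\varepsilon n}U^{O_\varepsilon(1)}$ for every $\varepsilon>0$. For numbers
of $o(n)$ bits, the base in Woeginger's question can therefore be brought
arbitrarily close to $1$, and this holds with weights. In
Section~\ref{s:lower} we show that time $2^{o(n)}$ for unrestricted numbers
would give the same for \textsc{Subset Sum}. See Table~\ref{tab}. Our constants
are enormous, and the algorithm is not meant to be practical.

\begin{table}[t]
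\centering
\begin{tabular}{l@{\quad}l@{\quad}l@{\quad}l}
\toprule
Weights & Processing times & Running time & \\
\midrule
arbitrary & arbitrary & $O^*(2^n)$ & \cite{HK}\\
unit & arbitrary & $O^*((2-\delta)^n)$ & \cite{CPPW}\\
$o(n)$ bits & $o(n)$ bits & $2^{o(n)}$ & Corollary~\ref{cor:main}\\
arbitrary & arbitrary & $2^{o(n)}$ only if so for \textsc{Subset Sum}
 & Theorem~\ref{thm:lower}\\
\bottomrule
\end{tabular}
\medskip
\caption{Exact algorithms for \prob{} with $n$ jobs.}\label{tab}
\end{table}

The idea is to cut an optimal schedule into $M$ segments, for a large constant
$M$, and to look up the cost of each segment in a table. A tensor network then
sums over all ways to distribute the jobs. However, telling the tables which
jobs they receive takes $\log M$ bits per job, which is more than network
contraction can save. We overcome this in three steps.

First, we guess the approximate positions of a small sample of the jobs. Only
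$O(n)$ precedence constraints then remain to be checked. The jobs that are
connected to the sample within their segment can be described with
$O(\log\log M)$ bits each.

Second, the other jobs form small components, whose numbers may all be
different. We send such a component to a table determined by its ratio of weight
to processing time, whichever segment it lies in. Sidney's
decomposition~\cite{Sidney} justifies this. These tables still read $\log M$
bits per job, but there can be far more than $M$ of them, and each is very
small.

Third, the resulting network has nodes of three very different sizes. A bound in
terms of the largest node, as in~\cite{Gaspers}, is too weak for it. In
Section~\ref{s:net} we prove a contraction theorem in which each class of nodes
gains according to its own size. It uses the crossing identity and the grid
argument of~\cite{Claude}, as presented in~\cite{Gaspers}. We prove both in the
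form we need, so the paper is self-contained.

{\bf Other related work.}
The new satisfiability algorithms have been extended to $k$-\textsc{Set Cover}
and Hamiltonicity by means of containers~\cite{KKN}, to the traveling
salesperson problem~\cite{TSP}, and to counting connected and acyclic
sets~\cite{Acyclic}. Closest to our topic is~\cite{Ordering}, on vertex-ordering
problems such as \textsc{Bandwidth}. Our sampling lemma is of the kind used by
Clarkson~\cite{Clarkson} and by Karger, Klein and Tarjan~\cite{KKT}. For a
different scheduling problem, the makespan of unit jobs on $o(n)$ machines, a
subexponential algorithm is due to Nederlof, Swennenhuis and
W\k{e}grzycki~\cite{NSW}. In polynomial time, \prob{} can be approximated within
a factor $2$, for instance through Sidney's decomposition~\cite{CM}, and this is
optimal under a variant of the Unique Games Conjecture~\cite{BK}.

\section{Preliminaries}

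Logarithms are binary, and $[E]$ is $1$ if the statement $E$ holds and $0$
otherwise. Constants in $O(\cdot)$ are absolute unless a subscript names a
parameter on which they depend.

We assume that $n\ge2$ and that $p_v\ge1$ for all $v$. To ensure the latter,
replace $p_v$ by $(nU+1)p_v+1$. This multiplies the cost of each schedule by
$nU+1$ and adds a number between $0$ and $nU$. Optimal schedules of the new
instance are therefore optimal for the old one, and $U$ grows polynomially.

For $X\subseteq V$, let $p(X)$ and $w(X)$ be the total processing time and
weight of $X$. If $X\neq\emptyset$, its \emph{ratio} is $\rho(X)=w(X)/p(X)$. Let
$\opt(X)$ be the minimum cost of the instance induced by $X$, with
$\opt(\emptyset)=0$. It can be computed in time $O^*(2^{|X|})$ from
\begin{equation}\label{eq:dp}
\opt(X)=\min\{\,p_v\,w(X)+\opt(X\setminus\{v\}) : v\text{ is minimal in }X\,\}.
\end{equation}
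A set $Y\subseteq X$ is \emph{initial} in $X$ if no job of $X\setminus Y$
precedes a job of $Y$. It is \emph{isolated} in $X$ if no job of $X\setminus Y$
is comparable with a job of $Y$. The \emph{components} of $X$, and distances in
$X$, refer to the comparability graph of $\prec$ restricted to $X$.

\begin{lemma}[Sidney~\cite{Sidney}]\label{lem:sidney}
If $I$ has maximum ratio among the non-empty initial sets of $X$, then some
optimal schedule of $X$ starts with the jobs of $I$.
\end{lemma}
\begin{proof}
Let $h=w-\rho(I)p$. Then $h(I)=0$, and $h(J)\le0$ for all initial sets $J$. In a
schedule of $X$, let $J_v$ be the set of jobs before $v$. The sum $\sum_vp_vC_v$
is the same for all schedules, and $\sum_vh_vC_v=\sum_vp_v(h(X)-h(J_v))$. So an
optimal schedule is one that maximizes $\sum_vp_vh(J_v)$. Move $I$ to the front,
keeping the order within $I$ and within $X\setminus I$. The result is a
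schedule, in which $J_v$ has become $J_v\cap I$ or $J_v\cup I$. The $h$-values
of these two initial sets are non-positive and sum to $h(J_v)$. Hence each is at
least $h(J_v)$. \qed
\end{proof}

The \emph{layers} $I_1,I_2,\dots$ of $X$ are obtained by repeatedly removing an
inclusion-maximal initial set of maximum ratio. By maximality, their ratios
strictly decrease. By Lemma~\ref{lem:sidney}, some optimal schedule of $X$
processes them in this order. No initial set of a layer $I_j$ has ratio above
$\rho(I_j)$. Consequently,
\begin{equation}\label{eq:iso}
\rho(Y)=\rho(I_j)\qquad\text{for every non-empty $Y$ isolated in $I_j$,}
\end{equation}
because both $Y$ and $I_j\setminus Y$ are initial in $I_j$.

\section{Networks with nodes of different sizes}\label{s:net}

\subsection{Measure}

A \emph{network} over a commutative ring $R$ is a loopless multigraph, whose
edges we call \emph{wires}. Each node has a table that maps the $0/1$
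assignments of its wires to $R$. The \emph{value} of the network is the sum,
over all $0/1$ assignments of all wires, of the product of the selected table
entries. Nodes can be \emph{merged} without changing the value, by multiplying
their tables and summing over the wires between them.

We measure progress by \emph{volume}. The volume of a set of nodes is the sum of
their degrees, and the volume of the network is that of all its nodes. Running
times in this section count ring operations, and omit factors polynomial in the
number of nodes and wires.

The following lemma is due to~\cite{Claude}; see \cite[Lemmas 7 and 8]{Gaspers}.

\begin{lemma}\label{lem:cross}
For $x,y,u,v\in\{0,1\}^k$ we have $[x=v][y=u]=T_{\rm row}+T_{\rm col}$, where
\[
T_{\rm row}=\sum_i\alpha_i(x,y)\,\beta_i(u,v),\qquad
T_{\rm col}=\sum_i\alpha'_i(x,u)\,\beta'_i(y,v).
\]
Each sum has at most $2^{1.8k}$ terms, and the functions are integer-valued and
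can be tabulated in time $2^{O(k)}$.
\end{lemma}
\begin{proof}
For single bits one checks that $[x=v][y=u]=[x=u][y=v]-(y-x)(v-u)$. Multiply
this over the $k$ coordinates and expand. Let $T_{\rm row}$ collect the terms
that use the second summand in at least $k/2$ coordinates, and $T_{\rm col}$ the
others.

The function $y-x$ and the indicators of $00$, $10$ and $11$ form a
$\mathbb Z$-basis of the integer functions of two bits $(x,y)$. Write
$T_{\rm row}$ in the corresponding product basis, with coefficients depending on
$(u,v)$. Only products with at most $k/2$ factors other than $y-x$ occur. There
are at most $2^k3^{k/2}\le2^{1.8k}$ of those. For $T_{\rm col}$, argue in the
same way with the basis formed by $[x=u]$ and the indicators of $01$, $10$ and
$11$. \qed
\end{proof}

The next lemma is a branching rule that decreases the volume. It is the grid
argument of \cite[Section 3]{Gaspers}, applied to the small nodes only.

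\begin{lemma}\label{lem:merge}
Let $g\ge100$ be an integer. Let $A$ be a set of nodes of volume at most
$\Lambda$, each of degree at most $B=\Lambda/g^{11}$, and let $e$ be the number
of wires with both ends in $A$. In time $O_g(2^{O(\Lambda/g)})$ we can write the
value of the network as the sum of the values of at most $2^{g^4}$ networks. In
each of them,
\begin{enumerate}
\item[(a)] $A$ is replaced by at most $g$ nodes of degree at most $2\Lambda/g$,
\item[(b)] the other nodes keep their degrees and tables, and
\item[(c)] the volume is smaller by at least $e/10-\Lambda/g$.
\end{enumerate}
\end{lemma}
\begin{proof}
While two nodes of $A$ have total degree at most $B$, merge them. A wire that
disappears lowers $e$ by $1$ and the volume by $2$, so it suffices to prove the
lemma for the resulting network. If $B<1$, at most one node is left, it has
degree $0$, and we are done. Otherwise $\Lambda\ge g^{11}$. Also
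$|A|\le2g^{11}+1$, since at most one node has degree at most $B/2$.

Place each node of $A$ independently and uniformly on a square of a $g\times g$
grid. The number $Y$ of wires between two given distinct squares has mean
$2e/g^4\le\Lambda/g^4$. A wire inside $A$ shares a node with at most $2B$ wires,
so $\mathrm{Var}\,Y\le2B\cdot\mathrm E\,Y\le2\Lambda^2/g^{15}$. By Chebyshev's
inequality, $Y<2e/g^4-\Lambda/g^5$ has probability at most $2/g^5$. The volume
of a given row or column has mean at most $\Lambda/g$ and variance at most
$B\Lambda/g$, so it exceeds $2\Lambda/g$ with probability at most $g^{-10}$.
There are fewer than $g^4/2$ pairs of squares, and $2g$ rows and columns. Hence
in some placement all rows and columns have volume at most $2\Lambda/g$, and any
two squares are joined by at least
\[
k=\max\{0,\lceil 2e/g^4-\Lambda/g^5\rceil\}
\]
wires. We find one by trying all $O_g(1)$ placements.

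Two rows and two columns determine a \emph{rectangle}. There are
$N=\binom g2^2$ rectangles, and no two share a diagonal. In each rectangle,
choose $k$ wires on each diagonal and cut them in the middle. Let $x,y,u,v$ be
the values of the half-wires at the upper left, upper right, lower left and
lower right corner. Multiplying by $[x=v][y=u]$ undoes the cuts. Apply
Lemma~\ref{lem:cross} to every rectangle and expand into $2^N$ terms.

Consider a term in which at least half of the rectangles carry $T_{\rm row}$.
For such a rectangle, give the factor $\alpha_i$ to its upper row and $\beta_i$
to its lower row. Transmit $i$ on $\lceil1.8k\rceil\le2k$ new wires between
these rows, where unused indices get the value $0$. For a rectangle carrying
$T_{\rm col}$, transmit $(x,y)$ on $2k$ new wires to the lower row, and give the
whole factor to that row. Now merge each row with its factors, summing over its
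half-wires. In the other terms, at least half of the rectangles carry
$T_{\rm col}$, and we treat the columns in the same way.

The degree of a new node is at most the former volume of its row or column. This
gives (a) and the running time, and (b) is clear. At least $N/2$ rectangles lose
at least $k/5-1$ wires each, and none gains a wire. Since
$(1-2/g)g^4/4\le N\le g^4/4$ and $e\le\Lambda/2$, the volume drops by at least
\[
N\Big(\frac k5-1\Big)\ \ge\ \Big(1-\frac2g\Big)\frac e{10}
-\frac{\Lambda}{20g}-\frac{g^4}4\ \ge\ \frac e{10}-\frac\Lambda g\,.
\]
This proves (c). \qed
\end{proof}

\subsection{Algorithm}

We apply Lemma~\ref{lem:merge} repeatedly, with coarser and coarser grids. A
large node is left alone until the grid is coarse enough for it. By then the
volume contributed by the smaller nodes has shrunk.

\begin{theorem}\label{thm:net}
Fix reals $1\le a_1\le\dots\le a_t$. Let $L>0$, and suppose that the nodes of a
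network are partitioned into tiers $1,\dots,t$ such that, for every $i$,
\begin{enumerate}
\item[(a)] tiers $1,\dots,i$ together have volume at most $a_iL$, and
\item[(b)] every node of tier $i$ has degree at most $L\cdot2^{-(11a_i)^{85}}$.
\end{enumerate}
Then the value of the network can be computed in time $O_{a_t}(2^{O(L)})$, where
the constant in the exponent is absolute.
\end{theorem}
\begin{proof}
For $j\ge0$ let $g_j=100^{12^j}$, $L_j=1.03^jL$ and $B_j=L_j/g_j^{11}$. The
sequence $B_j$ is decreasing. Let $j_i$ be the least $j$ with $1.03^j\ge10a_i$.
Since $12\le1.03^{85}$,
\[
\log g_{j_i}^{11}\le74\cdot12^{j_i}\le74\,(10.3\,a_i)^{85}\le(11a_i)^{85}.
\]
So the nodes of tier $i$ have degree at most $B_{j_i}$. If such a node has
degree above $B_j$, then $j>j_i$ and hence $a_iL\le L_j/10$. By (a), the
original nodes of degree above $B_j$ therefore have volume at most $L_j/10$, for
every $j$.

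Say that a network is \emph{at level $j$} if its volume is at most $L_j$ and all
its nodes of degree above $B_j$ are original. The input is at level $j_t$. Given
a network at level $j\ge1$ with volume $W\le L_j$, apply Lemma~\ref{lem:merge}
with $g=g_j$ and $\Lambda=L_j$ to the nodes of degree at most $B_j$. At most
$L_j/10$ wires touch another node, so $e\ge W/2-L_j/10$. Each resulting network
has volume at most
\[
W-\frac1{10}\Big(\frac W2-\frac{L_j}{10}\Big)+\frac{L_j}{100}
\ \le\ 0.97L_j\ \le\ L_{j-1}.
\]
Its nodes that are not original have degree at most
$2L_j/g_j=2.06L_{j-1}/g_{j-1}^{12}\le B_{j-1}$. So it is at level $j-1$.

We arrive at $O_{a_t}(1)$ networks at level $0$. They have at most $L/2$ wires
each and are evaluated by brute force. All steps fit the time bound, because
$L_j/g_j\le L$. \qed
\end{proof}

\section{Instances with short numbers}\label{s:main}

Let $m$ be a sufficiently large integer, and set
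\[
M=2^m,\quad G=2^{m^{100}},\quad r=m^{101},\quad D=r^2,\quad \Delta=8D,\quad
K=(2D)^r .
\]
We assume that $n$ is sufficiently large in terms of $m$, and otherwise use
\eqref{eq:dp}.

\subsection{Cells}

A \emph{threshold set} consists of at most $G$ fractions, with numerators in
$\{0,\dots,U\}$ and denominators in $\{1,\dots,U\}$. It partitions the real line
into \emph{zones}: the thresholds themselves, called \emph{points}, and the
maximal open intervals that avoid them, called \emph{gaps}.

A \emph{cell} is a pair consisting of an index $i\in\{1,\dots,M\}$ and a zone.
It is a \emph{point cell} or a \emph{gap cell} according to its zone. We order
the cells by increasing index and then by decreasing zone, and identify them
with $1,\dots,q$, where $q\le3MG$. A labeling $\lambda\colon V\to\{1,\dots,q\}$
is \emph{monotone} if $v\prec u$ implies $\lambda(v)\le\lambda(u)$.

\begin{lemma}\label{lem:cells}
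There are a threshold set and a monotone labeling $\lambda^*$ whose classes
$V_c=\{v:\lambda^*(v)=c\}$ have the following properties.
\begin{enumerate}
\item[(a)] Some optimal schedule processes $V_1,\dots,V_q$ in this order.
\item[(b)] Every non-empty set isolated in $V_c$ has its ratio in the zone of $c$.
\item[(c)] If $c$ is a point cell with threshold $\theta$, then $|V_c|\le2n/M$,
and no initial set of $V_c$ has ratio above $\theta$.
\item[(d)] For each gap, the classes of its $M$ cells contain at most $n/G$ jobs
in total.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut an optimal schedule into $M$ segments of at most $\lceil n/M\rceil\le2n/M$
consecutive jobs. Rearrange each segment optimally so that it processes its
layers in order. The whole schedule stays feasible and optimal. Let $\rho_v$ be
the ratio of the layer containing $v$. Sort all jobs by $\rho_v$, and take as
thresholds the values at the positions divisible by $\lfloor n/G\rfloor+1$.
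Label each job $v$ with the index of its segment and the zone of $\rho_v$.

The ratios of the layers decrease within a segment. This gives (a) and
monotonicity. The choice of thresholds gives (d). The class of a point cell is
empty or a single layer, which gives (c). Finally, $V_c$ is a union of layers
with ratios in the zone of $c$. A set isolated in $V_c$ meets each of these
layers in an isolated set. By \eqref{eq:iso}, its ratio is a weighted average of
their ratios, and (b) follows. \qed
\end{proof}

\subsection{Samples}

A \emph{sample} is a set $S$ of at most $8n/r$ jobs, each labeled with a cell.
For a job $v$, let $\lo(v)$ be the largest label of a job $s\in S$ with
$s\preceq v$, or $1$ if there is none. Let $\hi(v)$ be the smallest label of a
job $s\in S$ with $s\succeq v$, or $q$ if there is none. Placing $v$ in cell $c$
imposes a new restriction only on the jobs in
\[
\Gamma^+(v,c)=\{u\succ v:\lo(u)<c\}\quad\text{and}\quad
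\Gamma^-(v,c)=\{u\prec v:\hi(u)>c\}.
\]
The cell $c$ is \emph{allowed} for $v$ if $\lo(v)\le c\le\hi(v)$ and both sets
have size at most $D$. Let $\Gamma(v)$ be the union of these sets over all cells
allowed for $v$. As $\Gamma^+(v,c)$ grows with $c$ and $\Gamma^-(v,c)$ shrinks,
we have $|\Gamma(v)|\le2D$. We say that $v$ is \emph{pinned at $c$} if
$c\in\{\lo(v),\hi(v)\}$. Two facts hold for every sample.
\begin{description}
\item[F1] Suppose that $\lambda(v)$ is allowed for every $v$, and that
$\lambda(v)\le\lambda(u)$ whenever $v\prec u$ and $u\in\Gamma(v)$. Then $\lambda$
is monotone.
\item[F2] Suppose that $u$ and $v$ are distinct comparable jobs, $c$ is allowed
for both, and $u$ is not pinned at $c$. Then $u\in\Gamma(v)$.
\end{description}
For F1, note that $v\prec u$ and $u\notin\Gamma(v)$ imply
$\lambda(v)\le\lo(u)\le\lambda(u)$. For F2, note that $\lo(u)<c<\hi(u)$.

\begin{lemma}\label{lem:sample}
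There is a sample $S$, labeled by $\lambda^*$, such that
\begin{enumerate}
\item[(a)] $\lambda^*(v)$ is allowed for every job $v$, and
\item[(b)] if a component of some $V_c$ has more than $r$ jobs, then each of its
jobs is at distance less than $r$, within the component, from a job of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
For any set labeled by $\lambda^*$ we have $\lo\le\lambda^*\le\hi$. Enlarging
the set can only shrink the sets $\Gamma^\pm(v,c)$.

Put each job into $S$ independently with probability $1/r$. Let
$\phi_v=|\Gamma^+(v,\lambda^*(v))|+|\Gamma^-(v,\lambda^*(v))|$ and
$\Phi=\sum_v\phi_v$. Fix a job $u$ and list its predecessors by non-increasing
label. If $v$ is the $k$th of them, then $u\in\Gamma^+(v,\lambda^*(v))$ requires
that none of the first $k$ is in $S$. The expected number of such $v$ is thus at
most $\sum_{k\ge1}(1-1/r)^k\le r$. The same holds for $\Gamma^-$, so
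$\mathrm E\,\Phi\le2rn$. Hence $r|S|/n+\Phi/(2rn)$ has expectation at most $2$,
and some outcome has $|S|\le2n/r$ and $\Phi\le4rn$. Add to $S$ the at most
$4n/r$ jobs with $\phi_v>D$. Every $v\in S$ has $\phi_v=0$, so (a) now holds.

For each component $C$ with more than $r$ jobs, take a rooted spanning tree and
partition its jobs by their depth modulo $r$. Add the root and a smallest of the
$r$ parts to $S$. These are at most $2|C|/r$ jobs, and they ensure (b). In total
$|S|\le8n/r$. \qed
\end{proof}

\subsection{Pieces and plans}

Fix a threshold set and a sample. A \emph{cluster at $v$} is a set $Q\ni v$ of
at most $K$ jobs, all reachable from $v$ inside $Q$ along arcs $(u,u')$ with
$u'\in\Gamma(u)$. A cluster with $k$ jobs is determined by a depth-first
traversal, which has $k-1$ forward and $k-1$ backward steps. So
\begin{equation}\label{eq:clusters}
\text{there are at most }4^{k-1}(2D)^{k-1}\le\Delta^k
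\text{ clusters of size $k$ at $v$.}
\end{equation}

A \emph{piece} is a pair $(Q,c)$, where the cell $c$ is allowed for all jobs of
$Q$, of one of two kinds.
\begin{itemize}
\item It is \emph{anchored} if $Q$ is a cluster at a job that is pinned at $c$.
\item It is \emph{free} if $Q$ is a cluster, no job of $Q$ is pinned at $c$, and
$\rho(Q)$ lies in the zone of $c$.
\end{itemize}
There are $O_m(n)$ pieces. By F2, the arcs inside a free piece can be reversed,
so $Q$ is a cluster at each of its jobs. Hence every job lies in $O_m(1)$ free
pieces.

We sort the pieces into \emph{groups}. Each point cell $c$ has a \emph{point
group} of \emph{capacity} $2n/M$, consisting of the anchored pieces $(Q,c)$.
Each gap has a \emph{gap group} of capacity $n/G$, consisting of all pieces, of
both kinds, in its $M$ cells. The free pieces in point cells belong to no group.
The \emph{load} of a set of pieces is the sum of their sizes $|Q|$.

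A \emph{plan} is a set of pieces with the following properties.
\begin{description}
\item[P1] The sets $Q$ of its pieces partition $V$. We let $\lambda(v)$ be the
cell of the piece containing $v$.
\item[P2] The labeling $\lambda$ is monotone.
\item[P3] For each of its free pieces $(Q,c)$, the set $Q$ is isolated in
$\lambda^{-1}(c)$.
\item[P4] In each group, its pieces have load at most the capacity.
\item[P5] In each point cell, the union of its anchored pieces is empty or has
the threshold of the cell as its ratio.
\end{description}
A plan divides $V$ into \emph{parts}. A gap cell $c$ has the single part
$\lambda^{-1}(c)$. In a point cell, each free piece is a part, and the union of
the anchored pieces is one more part. Empty parts are ignored. With
$P_c=p(\lambda^{-1}(c))$ and $W_c=w(\lambda^{-1}(c))$, the \emph{cost} of the
plan is
\begin{equation}\label{eq:cost}
\sum_X\opt(X)+\frac12\Big(\sum_cP_cW_c-\sum_Xp(X)w(X)\Big)
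+\sum_{c<c'}P_cW_{c'}\,,
\end{equation}
where $X$ ranges over the parts.

\begin{lemma}\label{lem:plan}
For every threshold set and sample, every plan has cost at least $\opt(V)$. For
those of Lemmas~\ref{lem:cells} and~\ref{lem:sample}, some plan has cost
$\opt(V)$.
\end{lemma}
\begin{proof}
Given a plan, process the cells in order. Within a cell, process the parts one
after another, each in an optimal order. By P2 and P3 this is a schedule. Its
cost is $\sum_X\opt(X)$ plus $p(X)w(X')$ for every pair of parts with $X$ before
$X'$. Distinct parts of the same cell have the same ratio, by P5 and the
definition of free pieces. For them $p(X)w(X')=p(X')w(X)$. So the cost of the
schedule is \eqref{eq:cost}, which proves the first claim.

For the second claim, consider a component $C$ of a class $V_c$. The cell $c$ is
allowed for all its jobs. Suppose first that no job of $C$ is pinned at $c$.
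Then $C\cap S=\emptyset$, so $|C|\le r\le K$ by Lemma~\ref{lem:sample}(b). By F2
and Lemma~\ref{lem:cells}(b), $(C,c)$ is a free piece.

Otherwise, every job of $C$ is at distance less than $r$ from a pinned job. This
is trivial if $|C|\le r$, and follows from Lemma~\ref{lem:sample}(b) if $|C|>r$.
A breadth-first search from all pinned jobs partitions $C$ into trees of depth
less than $r$, in which only the roots are pinned. By F2, the children of a job
$v$ lie in $\Gamma(v)$. So each tree has at most $K$ jobs and gives an anchored
piece.

These pieces satisfy P1--P3 with $\lambda=\lambda^*$. They satisfy P4 by
Lemma~\ref{lem:cells}(c) and (d). They satisfy P5 by Lemma~\ref{lem:cells}(b),
since the anchored pieces of a cell cover a union of components.

By Lemma~\ref{lem:cells}(a), it remains to see that the schedule of this plan
orders each $V_c$ optimally. This is clear for gap cells. In a point cell with
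threshold $\theta$, every part is isolated in $V_c$ and has ratio $\theta$. By
Lemma~\ref{lem:cells}(c), it is an initial set of maximum ratio in any union of
parts that contains it. Now apply Lemma~\ref{lem:sidney} repeatedly. \qed
\end{proof}

The next lemma says that the pieces chosen in a group have a short description.
Let $\nu(\mathcal G)=\sum_{(Q,c)\in\mathcal G}(2\Delta)^{-|Q|}$ for a group
$\mathcal G$.

\begin{lemma}\label{lem:count}
The sum of $\nu(\mathcal G)$ is at most $2n$ over the point groups, and at most
$2Mn$ over the gap groups. If $\mathcal G$ has $N\ge1$ subsets of load $\ell$,
then
\begin{equation}\label{eq:count}
\log N\le\ell\log(2\Delta/t)+2t\,\nu(\mathcal G)
\qquad\text{for all }0<t\le1 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:clusters}, the sum of $(2\Delta)^{-|Q|}$ over the clusters at a
given job is at most $1$. A job is pinned at no more than two cells, so the
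anchored pieces contribute at most $2n$. The ratio of a cluster determines a
zone, so the cluster occurs in at most $M$ free pieces. These contribute at most
$Mn$, and $2n+Mn\le2Mn$.

For \eqref{eq:count}, let $z=t/(2\Delta)$. Since
$z^{|Q|}\le t\,(2\Delta)^{-|Q|}$, we have
$Nz^\ell\le\prod_{(Q,c)\in\mathcal G}(1+z^{|Q|})\le\exp(t\,\nu(\mathcal G))$.
\qed
\end{proof}

\subsection{Algorithm}

We record the cost of a plan in a monomial. A part $X$ in cell $c$ has the
monomial
\[
\xi_c^{\,p(X)}\,\eta_c^{\,w(X)}\,\sigma^{\opt(X)}\,\tau^{\,p(X)w(X)},
\]
and the monomial of a plan is the product over its parts. Its exponents are at
most $U^2$, and they determine \eqref{eq:cost}.

\step{1} Branch over all threshold sets and all samples. List the pieces, and
let $b$ be their number. Let $R$ be the ring of polynomials in these $2q+2$
indeterminates with coefficients modulo $2^{b+1}$, where every monomial with an
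exponent above $U^2$ is set to zero.

\step{2} Split each group into as few \emph{batches} as possible, each of at
most $\lceil\sqrt n\rceil$ pieces. There are $O_m(\sqrt n)$ batches. Branch over
all ways to prescribe a load in $\{0,\dots,n\}$ for each batch. Discard the
branch if the loads sum to more than $n$, if those of some group exceed its
capacity, or if some batch has no subset of the prescribed load.

\step{3} Build a Boolean circuit with an input $x_{Q,c}$ for each piece that
checks P1--P3. It has $O_m(n)$ gates of fan-in at most two, as follows. For P1,
check that each job lies in exactly one chosen piece. There are at most $Kb$
incidences between jobs and pieces. From them, also compute the $qn$ bits
$[\lambda(v)=c]$. For P2, by F1 it suffices to compare $\lambda(v)$ with
$\lambda(u)$ for $u\in\Gamma(v)$. By F2, condition P3 fails exactly if there are
a job $u$ and a chosen free piece $(Q,c)$ with $\lambda(u)=c$, $u\notin Q$ and
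$Q\cap\Gamma(u)\ne\emptyset$. For each $u$, only $O_m(1)$ free pieces meet
$\Gamma(u)$.

\step{4} Build a network over $R$ from the following nodes.
\begin{itemize}
\item \emph{Circuit nodes.} Each gate becomes a node whose $0/1$ table checks
its output bit. Bits are copied by equality nodes of degree three, and a final
node requires the circuit to accept. Each input $x_{Q,c}$ comes from a node of
degree one. Both entries of that node are $1$, except that for a free piece in a
point cell the entry for $x_{Q,c}=1$ is the monomial of the part $Q$.
\item \emph{Batch nodes.} Suppose that a batch has $N$ subsets of the prescribed
load, and number them. Its node reads copies of the inputs of the batch and has
$\lceil\log N\rceil$ further \emph{code wires}. Its entry is $1$ if the inputs
describe one of these subsets and the code wires hold its number, and $0$
otherwise.
\item \emph{Group nodes.} The code wires of all batches of a group end in one
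node, which decodes them into a set of pieces. Its entry is $0$ if a code is
invalid, if two pieces share a job, or if the group is a point group that
violates P5. Otherwise these pieces determine the parts that they cover, and the
entry is the product of the monomials of those parts.
\end{itemize}

\step{5} Compute the value of the network by Theorem~\ref{thm:net}. Evaluate
\eqref{eq:cost} for each monomial with a non-zero coefficient. Return the
minimum over all branches.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$, an optimal schedule for \prob{} can be computed
deterministically in time $2^{\varepsilon n}U^{O_\varepsilon(1)}$.
\end{theorem}
\begin{proof}
\emph{Correctness.} Consider a branch and a set of pieces, given by the inputs.
If the set is a plan with the prescribed loads, then exactly one assignment of
the other wires passes all checks, and it contributes the monomial of the plan.
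Otherwise the set contributes nothing. Here P4 is enforced by Step~2. The value
of the network is thus the sum of the monomials of these plans. There are at
most $2^b$ plans, so none of their monomials vanishes in $R$. Every plan has the
prescribed loads in some branch. By Lemma~\ref{lem:plan}, the algorithm returns
$\opt(V)$.

\emph{Degrees.} Let $\ell$ be the sum of the prescribed loads in a group. The
product of the numbers $N$ of its batches is at most the number of subsets of
the group with load $\ell$. So the degree of its node is at most the right-hand
side of \eqref{eq:count}, plus $O_m(\sqrt n)$ for rounding. There are $O_m(1)$
groups and $n$ is large, so the rounding is absorbed in the bounds below. Recall
that each $\ell$ is at most the capacity, that the values $\ell$ sum to at most
$n$, and that $\log\Delta=O(\log m)$.

Tier 1 consists of the nodes of the point groups. Taking $t=1$ in
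Lemma~\ref{lem:count} bounds its volume by $O(n\log m)$. Taking $t=1/M$ bounds
each degree by $O(nm/2^m)$.

Tier 2 consists of the nodes of the gap groups. Taking $t=1/M$ bounds its volume
by $O(nm)$. Taking $t=1/(MG)$ bounds each degree by
$O(nm^{100}/2^{m^{100}})$.

Tier 3 consists of all other nodes. Its volume is $O_m(n)$, and its degrees are
$O(\sqrt n)$.

Let $L=n/\log m$. Condition (a) of Theorem~\ref{thm:net} holds with
\[
a_1=O(\log^2m),\qquad a_2=O(m\log m),\qquad a_3=O_m(1).
\]
As $m$ grows, $(11a_1)^{85}=o(m)$ and $(11a_2)^{85}=o(m^{100})$. So condition
(b) holds for tiers 1 and 2 when $m$ is large. It holds for tier 3 when $n$ is
large in terms of $m$.

\emph{Running time.} There are $U^{O_m(1)}$ threshold sets. Since
$\log q=O(m^{100})$, the number of samples is at most
\[
\sum_{i\le8n/r}\binom ni q^i\le2^{O((n/r)\log(rq))}=2^{O(n/m)}.
\]
Step~2 has $2^{O_m(\sqrt n\log n)}$ branches. Every table has at most $2^L$
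entries. A part has at most $2n/M$ jobs, so its monomial is found in time
$O^*(2^{2n/M})$ by \eqref{eq:dp}. An operation in $R$ takes time $U^{O_m(1)}$.
By Theorem~\ref{thm:net}, we obtain $\opt(V)$ in time
$2^{O(n/\log m)}U^{O_m(1)}$, where the constant in the first exponent is
absolute. It remains to choose $m$ large in terms of $\varepsilon$.

An optimal schedule is recovered job by job from \eqref{eq:dp}, with $O(n^2)$
calls on induced instances. \qed
\end{proof}

The algorithm is uniform in $m$. Run it for all sufficiently large $m$ in
parallel, giving run $m$ a $2^{-m}$ share of the time, and stop when the first
run ends. This single algorithm meets the bound of Theorem~\ref{thm:main} for
every $\varepsilon$.

\begin{corollary}\label{cor:main}
On instances whose processing times and weights have $o(n)$ bits, \prob{} can be
solved deterministically in time $2^{o(n)}$.
\end{corollary}

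\section{Lower bounds}\label{s:lower}

We show that long numbers are an obstacle of a different kind. The reduction
combines two known ideas. One is to express the length of an interval by two
jobs, as in Lawler's reduction from linear arrangement~\cite{Lawler}. The other
is to express \textsc{Partition} as a weighted completion time on two
machines~\cite{BCS}.

\begin{theorem}\label{thm:lower}
\textsc{Partition} with $N$ positive integers of sum $A$ reduces in polynomial
time to \prob{} with $3N+1$ jobs and $U\le(2NA)^{O(1)}$. Hence, if \prob{} with
arbitrary numbers can be solved in time $O^*(2^{o(n)})$, then
\textsc{Subset Sum} with $N$ numbers can be solved in time $O^*(2^{o(N)})$.
\end{theorem}
\begin{proof}
Let the integers be $a_1,\dots,a_N$, and let $H=(2N+1)A+1$. Create a job $z$ and
jobs $d_i,v_i,u_i$ for each $i$. The order is generated by $d_i\prec z\prec u_i$
and $d_i\prec v_i\prec u_i$. Job $v_i$ has processing time $Ha_i$, and all other
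jobs have processing time $1$. Let $h$ be $-a_i$ on $d_i$, $a_i$ on $u_i$, and
$0$ elsewhere. The weights are $w=h+Ap\ge0$. The sum $\kappa=\sum_vp_vC_v$ is
the same for all schedules, and the cost of a schedule is
\[
A\kappa+\sum_ia_i\,(C_{u_i}-C_{d_i}).
\]

Let $s_i$ be the sum of $a_j$ over the jobs $v_j$ scheduled between $z$ and
$v_i$, including $v_i$ itself. Every schedule has $C_{u_i}-C_{d_i}\ge Hs_i$.
Conversely, take any order of $z,v_1,\dots,v_N$. Insert $d_i$ in the space just
before the earlier of $z$ and $v_i$, and $u_i$ in the space just after the later
one. This gives a schedule with $C_{u_i}-C_{d_i}\le Hs_i+2N+1$ for all $i$.
Therefore $\lfloor(\opt(V)-A\kappa)/H\rfloor$ is the minimum of $\sum_ia_is_i$
over all orders.

If $A_1$ and $A_2$ are the sums of the $a_i$ with $v_i$ before and after $z$,
then $\sum_ia_is_i=(A_1^2+A_2^2+\sum_ia_i^2)/2$. The minimum equals
$A^2/4+\sum_ia_i^2/2$ exactly if the integers can be split into two sets of
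equal sum. Finally, \textsc{Subset Sum} reduces to \textsc{Partition} by adding
two numbers. \qed
\end{proof}

This reduction uses long weights as well as long processing times. We leave open
whether instances with unit weights and unrestricted processing times can be
solved in time $O^*(2^{o(n)})$.

\end{document}
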